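# The Boltzmann and Landau Equations with Moderately Soft Potentials and Measure Initial Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spatially homogeneous Boltzmann equation without angular cutoff, and the Landau equation, for moderately soft potentials $-\nu<\gamma<0$, where $\nu=2$ in the Landau case. We prove that both equations have a unique weak solution starting from any probability measure with a finite moment of order $\gamma+\nu$. This is the largest class on which the collision integral converges, and it allows atoms and infinite energy. We also obtain Lipschitz stability in Wasserstein distance, and convergence of Kac's process without any regularity of the initial data.

## 1. Introduction & Main Results

Consider a spatially homogeneous dilute gas in $\mathbb R^3$, and let $\mu_t$ be the law of the velocity of a typical particle. A collision between velocities $v,v_*$, with $z=v-v_*$, is described by a deflection angle $\theta\in(0,\pi/2]$ and a unit vector $e\perp z$. It changes the velocities to $v+a$ and $v_*-a$, where
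$$a=-\sin^2(\theta/2)\,z+\tfrac12\sin\theta\,|z|\,e. \tag{1.1}$$
Collisions occur at rate $|z|^\gamma\beta(\theta)d\theta$, with $e$ uniform on its circle. We assume that $\beta$ is measurable and that, for some $c_0>0$ and $\nu\in(0,2)$,
$$c_0\theta^{-1-\nu}\le\beta(\theta)\le c_0^{-1}\theta^{-1-\nu}. \tag{1.2}$$
Writing $\mathrm{Av}$ for the average over $e$, the effect of these collisions on a test function is
$$\mathcal K_z\phi(v)=|z|^\gamma\int_0^{\pi/2}\mathrm{Av}\big[\phi(v+a)-\phi(v)\big]\beta(\theta)\,d\theta. \tag{1.3}$$

**The Landau Equation.** We treat the Landau equation at the same time, as the case $\nu=2$. If $\Pi_z$ is the orthogonal projection onto $z^\perp$, then (1.3) is replaced by
$$\mathcal K_z\phi(v)=\tfrac12|z|^{2+\gamma}\,\Pi_z:\nabla^2\phi(v)-2|z|^\gamma z\cdot\nabla\phi(v). \tag{1.4}$$
In both cases $\mathcal K_0=0$.

**Moderately Soft Potentials.** Our standing assumption is
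$$-\nu<\gamma<0,\qquad\text{and we write}\qquad\alpha:=\gamma+\nu\in(0,2). \tag{1.5}$$
A repulsive potential $r^{-k}$ gives $\gamma=1-4/k$ and $\nu=2/k$, so (1.5) covers $2<k<4$. For the Landau equation it covers $-2<\gamma<0$.

**Measure Solutions.** We write $\langle\phi,\mu\rangle=\int\phi\,d\mu$ and
$$\mathcal S\phi(v,v_*)=\tfrac12\big(\mathcal K_{v-v_*}\phi(v)+\mathcal K_{v_*-v}\phi(v_*)\big).$$
A *weak solution* is a weakly continuous family $(\mu_t)$ of probability measures such that $\langle|v|^\alpha,\mu_t\rangle$ is locally integrable in time and, for all $\phi\in C_c^2(\mathbb R^3)$,
$$\langle\phi,\mu_t\rangle=\langle\phi,\mu_0\rangle+\int_0^t\langle\mathcal S\phi,\mu_s\otimes\mu_s\rangle\,ds. \tag{E}$$
The definition involves no density, no entropy inequality and no energy condition.

**Kac's Process.** We identify empirical measures $N^{-1}\sum_i\delta_{v_i}$ with points of $(\mathbb R^3)^N$ up to permutation. For a symmetric function $F\in C^2((\mathbb R^3)^N)$, let $F_{ij}(h)$ be the value of $F$ after $v_i,v_j$ are replaced by $v_i+h,v_j-h$, and set
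$$\mathcal G^NF=\frac1N\sum_{i<j}\mathcal K_{v_i-v_j}F_{ij}(0). \tag{1.6}$$
A *Kac process* is any càdlàg solution of the martingale problem for $\mathcal G^N$ which keeps its initial momentum and energy.

**Distances and Moments.** Let $\mathcal P_q$ be the set of probability measures with a finite $q$-th moment. For $q\in\{\alpha,2\}$ we put
$$\mathcal W_q(\mu,\tilde\mu)^2=\inf_\pi\int\min\big(|v-\tilde v|^2,|v-\tilde v|^q\big)\,\pi(dv,d\tilde v),$$
where $\pi$ runs over the couplings of $\mu$ and $\tilde\mu$. Thus $\mathcal W_2$ is the usual quadratic Wasserstein distance. With the convention $|0|^\gamma=\infty$, we also write
$$m(\mu)=\langle|v-v_*|^\alpha,\mu\otimes\mu\rangle,\qquad I(\mu)=\langle|v-v_*|^\gamma,\mu\otimes\mu\rangle.$$
The quantity $m(\mu)$ vanishes exactly when $\mu$ is a Dirac mass.

**A Cost Weighted by the Solution.** Under Tanaka's coupling, the squared distance between two coupled particles grows at a rate proportional to
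$$J_t(v)=\int|v-v_*|^\gamma\mu_t(dv_*).$$
For hard potentials, $J_t$ is unbounded at infinity. Heydecker [17] overcame this by multiplying the cost by $1+|v|^p+|\tilde v|^p$. Collisions make this weight decrease, and for large $p$ the resulting negative Povzner term cancels the growth.

For soft potentials, $J_t$ is instead infinite wherever $\mu_t$ is too concentrated. These points depend on the solution, so we let the weight depend on it too. We use
$$1+\Lambda V_t(v)+\Lambda\tilde V_t(\tilde v),\qquad V_t=U*\mu_t,\quad\tilde V_t=U*\tilde\mu_t,$$
where $U$ is a smooth version of $(r^\alpha-|y|^\alpha)_+$. Grazing collisions with distant particles separate close pairs. This makes $V_t$ decrease at rate $\lambda J_t$, up to a bounded error, with $\lambda$ independent of $r$. Since $V_t\le r^\alpha$, we can take $\Lambda$ large enough to cancel the growth, and then $r$ small enough to keep the weight between $1$ and $3$.

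### 1.1 Main Results

All statements apply to both (1.3) and (1.4), under (1.5). The other results rest on the following estimate.

**Theorem 1 (Wasserstein Stability of Weak Solutions).** *Let $A\ge1$, $T<\infty$ and $q\in\{\alpha,2\}$. There is a constant $C$, depending only on $A$, $T$ and the kernel, with the following property. If $(\mu_t),(\tilde\mu_t)$ are weak solutions on $[0,T]$, with $\mu_0,\tilde\mu_0\in\mathcal P_q$ and $m(\mu_0),m(\tilde\mu_0)\in[A^{-1},A]$, then*
$$\sup_{t\le T}\mathcal W_q(\mu_t,\tilde\mu_t)\le C\,\mathcal W_q(\mu_0,\tilde\mu_0).$$

The first consequence is a complete Cauchy theory.

**Theorem 2 (Well-Posedness in the Optimal Class).** *For every $\mu_0\in\mathcal P_\alpha$, there is exactly one weak solution $(\mu_t)_{t\ge0}$ starting at $\mu_0$. Moreover:*

*i). The solution is continuous in $\mathcal W_\alpha$. If $\mu_0\in\mathcal P_2$, it conserves momentum and energy.*

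*ii). If $\mu_0$ is not a Dirac mass, then $\int_0^TI(\mu_t)\,dt<\infty$ for all $T$.*

*iii). The class $\mathcal P_\alpha$ cannot be enlarged: if a probability measure $\mu$ is not in $\mathcal P_\alpha$, then $\mathcal S\phi\notin L^1(\mu\otimes\mu)$ for some $\phi\in C_c^2$.*

The second is propagation of chaos in the same generality.

**Theorem 3 (Convergence of Kac's Process).** *A Kac process exists from every empirical measure. Let $\mu_0\in\mathcal P_\alpha$, and let $(\mu^N_t)$ be any Kac processes whose deterministic initial data satisfy $\mathcal W_\alpha(\mu_0^N,\mu_0)\to0$. Then, for all $T$,*
$$\sup_{t\le T}\mathcal W_\alpha(\mu^N_t,\mu_t)\to0\quad\text{in probability}.$$

Independent initial velocities of law $\mu_0$ are covered by conditioning. We make no claim for $\gamma+\nu\le0$. The constant in Theorem 1 is not uniform in $T$, and we give no rate in Theorem 3.

### 1.2 Plan of the Paper

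i). The introduction ends with a review of earlier work.

ii). Section 2 introduces bounded approximations of the transport costs.

iii). Section 3 parametrises and couples the collisions, and states the Tanaka estimate.

iv). Section 4 controls the moments of an arbitrary weak solution.

v). Section 5 constructs the weight and states its Povzner inequality.

vi). Section 6 shows how to differentiate a transport cost along two weak solutions.

vii). Section 7 proves Theorem 1, and Section 8 deduces Theorems 2 and 3.

viii). Section 9 contains the two pointwise calculations postponed from Sections 3 and 5.

### 1.3 Literature Review

**1. Weighted Tanaka Couplings.** The coupling is due to Tanaka [22], for Maxwell molecules. We use the parametrisation of Fournier and Guérin [8]. The idea of cancelling the bad terms by the dissipation of a weight comes from Heydecker [17]. Fournier and Heydecker [11] applied it to the Landau equation with hard potentials. In both papers the weight is a power of the velocity.

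Weights built from an interaction potential of the solution appear in the $L^1$ theories of Bressan, Liu and Yang [2] and of Ha [16]. Absorbing a singular rate by a bounded potential is also the mechanism of Khasminskii's lemma [18]. Bounding a negative moment of the distance between two particles through the evolution of a small positive moment is a device used by Fournier and Jourdain [12]. For the differentiation of transport costs, see [1, 15].

**2. Well-Posedness for Soft Potentials.** For Maxwell molecules, uniqueness holds for all measures of finite energy [23], and for classes of infinite energy [3]. For soft potentials, weak solutions were constructed by Villani [24]. Morimoto, Wang and Yang [20] constructed them for measure data, including data of infinite energy. Regularising solutions from measure data are obtained in [7, 20].

Uniqueness has required regularity of the data. Desvillettes and Mouhot [4] work in weighted Sobolev spaces. Fournier and Mouhot [14] and Fournier and Guérin [8, 9] prove stability when $\sup_vJ_t(v)$ is integrable in time. In the range (1.5), they verify this for data with finite energy, finite entropy and, when $\gamma+\nu$ is small, a further moment.

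The results closest to ours are those of Fournier and Hauray [10] for the Landau equation, and of Xu [26] for the Boltzmann equation with $\nu<1$. Only one of the two solutions needs to be regular there, so uniqueness holds among measure solutions, but the initial datum must still have finite energy and entropy. Recently Dong, Guo and Ji [5] proved uniqueness in critical Sobolev spaces. We know of no earlier uniqueness theorem for soft potentials that covers all measures of finite energy, or any that reaches the class $\mathcal P_\alpha$.

**3. Propagation of Chaos.** Fournier and Mischler [13] prove convergence of Kac's process for the Boltzmann equation with $\gamma\in(-2,0)$, a larger range than ours, by propagating the Fisher information. Liu, Xu and Zhang [19] obtain a rate for data with finite Fisher information, and further quantitative results appear in [27, 28]. Theorem 3 is qualitative, but assumes nothing beyond the moment needed to write the equation. Once uniqueness is known, it follows by the compactness method of Sznitman [21].

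## 2. Transport Costs

Constants $c,C$ depend only on $\gamma,\nu,c_0$ unless stated otherwise. We write $x\asymp y$ when $cx\le y\le Cx$.

The function $\min(|v-\tilde v|,|v-\tilde v|^{q/2})$ is a metric on $\mathbb R^3$, and $\mathcal W_q$ is the associated Wasserstein distance of order two. Hence convergence in $(\mathcal P_q,\mathcal W_q)$ is equivalent to weak convergence together with uniform integrability of $|v|^q$ [25, Theorem 6.9].

Let $\psi_2(x)=|x|^2$. Let $\psi=\psi_\alpha$ be a smooth radial function, positive away from $0$, which equals $|x|^2$ for $|x|\le1$ and $|x|^\alpha$ for $|x|\ge2$. Let $\zeta$ be smooth and concave on $[0,\infty)$, with $\zeta(s)=s$ on $[0,1]$ and $\zeta$ constant on $[3,\infty)$. For $q\in\{\alpha,2\}$ and $M\ge1$, define
$$\chi(x)=M^q\zeta\big(M^{-q}\psi_q(x)\big),\qquad\bar\chi(s)=\min(s^2,s^q,M^q).$$
Then $\chi$ is smooth, is constant outside a compact set, equals $|x|^2$ on the unit ball, and increases to $\psi_q$ as $M\to\infty$. Uniformly in $M$,
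$$\chi(x)\asymp\bar\chi(|x|),\qquad|x||\nabla\chi(x)|+|x|^2|\nabla^2\chi(x)|\le C\chi(x). \tag{2.1}$$
The function $\bar\chi$ is nondecreasing, while $\bar\chi(s)/s^2$ is nonincreasing and at most $1$. In particular $\nabla^2\chi$ is bounded uniformly in $M$, and
$$\chi(x+y)\le C\big(\chi(x)+\chi(y)\big). \tag{2.2}$$

Let $\mathcal C_M(\mu,\tilde\mu)$ be the optimal transport cost for $\chi(v-\tilde v)$. Since $\bar\chi(s)\le\min(s^2,s^q)\le\bar\chi(s)+s^q1_{s>M}$, we have, for $\mu,\tilde\mu\in\mathcal P_q$,
$$\mathcal C_M(\mu,\tilde\mu)\le C\,\mathcal W_q(\mu,\tilde\mu)^2,\qquad\mathcal W_q(\mu,\tilde\mu)^2\le C\liminf_{M\to\infty}\mathcal C_M(\mu,\tilde\mu). \tag{2.3}$$

## 3. Parametrising and Coupling the Collisions

### 3.1 The Size of the Jumps

In the Boltzmann case, let $G$ be the inverse of $\theta\mapsto\int_\theta^{\pi/2}\beta$. By (1.2), $G$ is Lipschitz and
$$G(u)\asymp(1+u)^{-1/\nu},\qquad|G'(u)|\le C(1+u)^{-1-1/\nu}\ \text{ a.e.} \tag{3.1}$$
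Taking $\theta=G(u|z|^{-\gamma})$ in (1.1), we have
$$\mathcal K_z\phi(v)=\int_0^\infty\mathrm{Av}[\phi(v+a)-\phi(v)]\,du.$$
With $\bar a=\mathrm{Av}\,a=-\sin^2(\theta/2)z$, it follows from (1.1) that
$$|a|=|z|\sin(\theta/2),\qquad|\bar a|=|a|^2/|z|,\qquad|z+a|\ge|z|/\sqrt2. \tag{3.2}$$
Changing variables to $s=|a|$ gives, for Borel $h\ge0$,
$$\int_0^\infty h(|a|)\,du\asymp|z|^\alpha\int_0^{|z|/\sqrt2}h(s)\,s^{-1-\nu}ds. \tag{3.3}$$
In particular,
$$\int_0^\infty|a|^21_{|a|\le\ell}\,du\le C|z|^\alpha\min(\ell,|z|)^{2-\nu},\qquad\int_0^\infty1_{|a|>\ell}\,du\le C|z|^\alpha\ell^{-\nu}. \tag{3.4}$$

We write $\Gamma_z(\phi,\phi')=\mathcal K_z(\phi\phi')-\phi\mathcal K_z\phi'-\phi'\mathcal K_z\phi$ and $\Gamma_z\phi=\Gamma_z(\phi,\phi)$. Thus $\Gamma_z\phi(v)$ equals $\int\mathrm{Av}(\phi(v+a)-\phi(v))^2du$ in the Boltzmann case, and $|z|^\alpha|\Pi_z\nabla\phi(v)|^2$ in the Landau case.

**Lemma 3.1.** *For $\phi\in C_b^2$, the function $\mathcal S\phi$ is continuous. If $z=v-v_*$ and $B$ is the closed ball with diameter $[v,v_*]$, then*
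$$|\mathcal S\phi|\le C\|\phi\|_{C^2}|z|^\alpha,\qquad|\mathcal S\phi|\le C|z|^{2+\gamma}\sup_B|\nabla^2\phi|,\qquad\Gamma_z\phi\le C\|\phi\|_{C^1}^2|z|^\alpha. \tag{3.5}$$

*Proof.* In the Landau case, the bounds follow by applying the mean value theorem to $\nabla\phi(v)-\nabla\phi(v_*)$. In the Boltzmann case, $v+a$ and $v_*-a$ lie in $B$. Taylor's formula and $|z||\bar a|=|a|^2$ give
$$\big|\mathrm{Av}[\phi(v+a)+\phi(v_*-a)-\phi(v)-\phi(v_*)]\big|\le C|a|^2\sup_B|\nabla^2\phi|.$$
The left side is also at most $4\|\phi\|_\infty$, so (3.5) follows from (3.4). Continuity follows by dominated convergence for $z\ne0$, and from the second bound at $z=0$, since $\gamma>-2$. ∎

By truncation and dominated convergence, (E) therefore holds for all $\phi\in C_b^2$.

### 3.2 The Coupled Operator

For $z,\tilde z\ne0$ we define an operator $\mathcal K_{z,\tilde z}$ on functions $F(v,\tilde v)$.

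In the Boltzmann case, choose measurably a rotation $O$ taking $z/|z|$ to $\tilde z/|\tilde z|$, with $\|O-\mathrm{Id}\|=\big|z/|z|-\tilde z/|\tilde z|\big|$. This is Tanaka's alignment of the azimuths. Let $\tilde a$ be the jump (1.1) built from $\tilde z$, the angle $\tilde\theta=G(u|\tilde z|^{-\gamma})$ and the vector $Oe$. We set
$$\mathcal K_{z,\tilde z}F(v,\tilde v)=\int_0^\infty\mathrm{Av}[F(v+a,\tilde v+\tilde a)-F(v,\tilde v)]\,du.$$

In the Landau case, put $\sigma(z)=|z|^{\alpha/2}\Pi_z$ and $b(z)=-2|z|^\gamma z$. We let $\mathcal K_{z,\tilde z}$ be the generator of the pair $(\sigma(z)B_t+b(z)t,\ \sigma(\tilde z)B_t+b(\tilde z)t)$, where $B_t$ is a single Brownian motion.

In both cases, $\mathcal K_{z,\tilde z}$ reduces to $\mathcal K_z$ on functions of $v$ and to $\mathcal K_{\tilde z}$ on functions of $\tilde v$. We define $\Gamma_{z,\tilde z}$ as before. We also allow $\tilde z=0$, in which case $\tilde v$ does not move.

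We will need approximations of finite rate,
$$\mathcal K^n_{z,\tilde z}F(v,\tilde v)=n\,\mathbb E\big[F(v+h,\tilde v+\tilde h)-F(v,\tilde v)\big]. \tag{3.6}$$
In the Boltzmann case, $(h,\tilde h)=(a,\tilde a)$ with $u$ uniform on $[0,n]$. In the Landau case, $(h,\tilde h)$ is the above pair at time $1/n$. The law of $h$ depends only on $z$, and that of $\tilde h$ only on $\tilde z$.

For $F\in C_b^2$ we have $\mathcal K^n_{z,\tilde z}F\to\mathcal K_{z,\tilde z}F$ pointwise, and
$$|\mathcal K^n_{z,\tilde z}F|\le C\|F\|_{C^2}\big(|z|^\gamma+|z|^\alpha+|\tilde z|^\gamma+|\tilde z|^\alpha\big). \tag{3.7}$$
In the Boltzmann case, this follows from (3.2) and (3.4), using Taylor's formula when $|a|,|\tilde a|\le1$ and the supremum norm otherwise. In the Landau case, it follows from $|\sigma(z)|^2+|b(z)|\le C(|z|^\gamma+|z|^\alpha)$.

The next lemma bounds the growth of the unweighted cost. It is proved in Section 9.1.

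**Lemma 3.2 (Tanaka Estimate).** *Let $X(v,\tilde v)=\chi(v-\tilde v)$ and*
$$\Sigma=\big(1+|z|^\gamma+|\tilde z|^\gamma\big)\big(\chi(v-\tilde v)+\chi(z-\tilde z)\big)+|z-\tilde z|^q1_{|z-\tilde z|>M},$$
*where the term $|\tilde z|^\gamma$ is omitted if $\tilde z=0$. There is $C_0$, depending only on the kernel, such that for every $w\in C_b^2(\mathbb R^6)$ with values in $[1,3]$,*
$$|\mathcal K_{z,\tilde z}X|\le C_0\Sigma,\qquad|\Gamma_{z,\tilde z}(w,X)|\le\tfrac12X\,\Gamma_{z,\tilde z}w+C_0\Sigma.$$

## 4. Moment Estimates

**Lemma 4.1.** *For $q=\alpha$ and all $M\ge1$, we have $|\mathcal S\chi(v,v_*)|\le C(\psi(v)+\psi(v_*))$. The same bound holds for $\mathcal S\psi$.*

*Proof.* If $|v|^2+|v_*|^2\le1$, then $\mathcal S\chi=0$, because collisions conserve energy and $\chi=|\cdot|^2$ on the unit ball. Otherwise $\psi(v)+\psi(v_*)\ge c(1+|v|^\alpha+|v_*|^\alpha)$, and we distinguish two cases.

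If $|z|\le1$, the second bound in (3.5) gives $|\mathcal S\chi|\le C$. If $|z|>1$, Lemma 3.2 with $\tilde z=0$ and $\tilde v=0$ gives $|\mathcal K_z\chi(v)|\le C(\psi(v)+|z|^\alpha)$, and similarly at $v_*$.

Finally, $\mathcal S\psi(v,v_*)=\mathcal S\chi(v,v_*)$ once $M$ is large enough. ∎

**Proposition 4.2 (Moments of Weak Solutions).** *Let $(\mu_t)$ be any weak solution on $[0,T]$ with $\mu_0\in\mathcal P_\alpha$.*

*i). For $x\in\mathbb R^3$ and $R>0$, the function $y(t)=\int\psi((v-x)/R)\,\mu_t(dv)$ satisfies*
$$e^{-CR^\gamma t}y(0)\le y(t)\le e^{CR^\gamma t}y(0).$$
*In particular, if $\mu_0$ is a Dirac mass, then $\mu_t=\mu_0$ for all $t$.*

*ii). The solution is continuous in $\mathcal W_\alpha$. If $\mu_0\in\mathcal P_2$, it conserves momentum and energy.*

*iii). If $m(\mu_0)\in[A^{-1},A]$, there is $\kappa=\kappa(A,T)>0$ such that, for all $t\le T$,*
$$\inf_x\int|v-x|^\alpha\mu_t(dv)\ge\kappa,\qquad m(\mu_t)\le\kappa^{-1}.$$

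*Proof.* Dilating a test function by $R$ multiplies $\mathcal S$ by $R^\gamma$. We test (E) with $\chi((\cdot-x)/R)$, apply Lemma 4.1 and let $M\to\infty$. As $y$ is integrable by the definition of a weak solution, we find that $y$ is finite and
$$|y(t)-y(s)|\le CR^\gamma\int_s^ty,\qquad s\le t.$$
This proves i).

For the other items we use the comparison
$$|v|^\alpha1_{|v|\ge2R}\le R^\alpha\psi(v/R)\le C\min\big(R^{\alpha-2}|v|^2,|v|^\alpha\big). \tag{4.1}$$
The integral of the right side against $\mu_0$ tends to $0$ as $R\to\infty$. By i), $|v|^\alpha$ is therefore uniformly integrable for $t\le T$, which gives continuity in $\mathcal W_\alpha$.

Next, $R^2\psi(v/R)\le C|v|^2$ converges to $|v|^2$, and $R^\gamma\to0$. If $\mu_0\in\mathcal P_2$, then i) and Fatou's lemma give $\mu_t\in\mathcal P_2$. Dominated convergence then shows that $\int|v-x|^2\mu_t(dv)$ is constant in time for every $x$. This proves ii).

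For iii), let $k(\mu)=\inf_x\int|v-x|^\alpha\mu(dv)$, so that $k\le m\le4k$. From i) and (4.1), for every $R>0$,
$$c\,e^{-CR^\gamma T}\big(k(\mu_0)-(2R)^\alpha\big)\le k(\mu_t)\le(2R)^\alpha+Ce^{CR^\gamma T}k(\mu_0).$$
It remains to choose $(2R)^\alpha=1/(8A)$. ∎

## 5. A Povzner Inequality at Small Relative Velocities

Fix a nonincreasing function $\omega:[0,\infty)\to[0,1]$, smooth on $(0,\infty)$, with $\omega(s)=1-s^\alpha$ for $s\le1/2$ and $\omega(s)=0$ for $s\ge1$. For $r\in(0,1]$ and $\eta>0$, define
$$[y]=(|y|^2+\eta^2)^{1/2},\qquad U(y)=r^\alpha\omega([y]/r).$$
Then $U\in C_c^\infty$ is even and $0\le U\le r^\alpha$. The parameter $\eta$ only serves to make $U$ smooth.

The following lemma supplies the negative term. It is proved in Section 9.2.

**Lemma 5.1 (Povzner Estimate).** *There are $c_1,C_1>0$ and $\epsilon_0,\epsilon_1\in(0,1)$, depending only on the kernel, for which the following hold. Put*
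$$P(y,z)=-c_1|z|^\alpha[y]^\gamma+C_1\big(r^\alpha[y]^\gamma+r^\gamma|z|^\alpha\big),$$
*and let $0\le\Lambda r^\alpha\le\epsilon_1$ and $z\neq0$.*

*i). If $[y]\le\epsilon_0\min(r,|z|)$, then $\mathcal K_zU(y)\le-2c_1|z|^\alpha[y]^\gamma$.*

*ii). For all $y$, we have $\mathcal K_zU(y)+\Lambda\Gamma_zU(y)\le P(y,z)+C_1r^\alpha|z|^\gamma1_{|z|<[y]/8}$.*

*iii). For all $y$ and all $z$, including $z=0$, we have $\mathcal K_zU(y)+\mathcal K_{-z}U(y-z)\le P(y,z)+P(y-z,z)$.*

*iv). $\mathcal K_zU(y)=\Gamma_zU(y)=0$ unless $|z|\le2(r+|y-z|)$.*

Given a weak solution, we set
$$V_t=U*\mu_t,\qquad J^\eta_t(v)=\int[v-v_*]^\gamma\mu_t(dv_*),\qquad I^\eta(\mu_t)=\langle J_t^\eta,\mu_t\rangle.$$
As $\eta\downarrow0$, we have $J^\eta_t\uparrow J_t$ and $I^\eta\uparrow I$. By (E),
$$\partial_tV_t(v)=\big\langle\mathcal S[U(\cdot-v)],\mu_t\otimes\mu_t\big\rangle. \tag{5.1}$$
Lemma 3.1 and Proposition 4.2 show that this is bounded, jointly continuous and uniformly Lipschitz in $v$.

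**Proposition 5.2 (Dissipation of the Weight).** *Given $A$ and $T$, there are $\lambda,r_0,C_A>0$ such that the following holds. Let $(\mu_t)$ be a weak solution with $m(\mu_0)\in[A^{-1},A]$, and let $r\le r_0$, $\eta>0$ and $0\le\Lambda r^\alpha\le\epsilon_1$. Then, for $t\le T$,*
$$\partial_tV_t(v)\le-3\lambda J^\eta_t(v)+C_Ar^\gamma, \tag{5.2}$$
*and, whenever $J_t(v)<\infty$,*
$$\int\big(\mathcal K_{v-v_*}V_t(v)+\Lambda\Gamma_{v-v_*}V_t(v)\big)\,\mu_t(dv_*)\le\lambda J_t(v)+C_Ar^\gamma. \tag{5.3}$$
*Moreover,*
$$\int_0^TI(\mu_t)\,dt<\infty. \tag{5.4}$$

*Proof.* Let $\kappa$ be as in Proposition 4.2. Put $\lambda=c_1\kappa/4$, and choose $r_0\le1$ with $2C_1r_0^\alpha\le\lambda$.

Applying Lemma 5.1iii) in (5.1), we obtain
$$\partial_tV_t(v)\le\iint P(v_1-v,v_1-v_*)\,\mu_t(dv_1)\mu_t(dv_*)\le(-c_1\kappa+C_1r^\alpha)J^\eta_t(v)+C_1r^\gamma m(\mu_t).$$
This gives (5.2).

For (5.3), write $z=v-v_*$ and $y=v-v_1$, so that $y-z=v_*-v_1$. By Lemma 5.1ii) and iv),
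$$\mathcal K_zU(y)+\Lambda\Gamma_zU(y)\le C_1r^\alpha\big(|y|^\gamma+|z|^\gamma\big)+Cr^\gamma\big(1+|v_*-v_1|^\alpha\big).$$
We have $\mathcal K_zV_t(v)=\int\mathcal K_zU(y)\,\mu_t(dv_1)$. Jensen's inequality gives $\Gamma_zV_t(v)\le\int\Gamma_zU(y)\,\mu_t(dv_1)$. Integrating in $v_1$ and $v_*$ proves (5.3).

Finally, take $r=r_0$. Since $U$ is even, $\langle V_t,\mu_t\rangle-\langle V_s,\mu_s\rangle=\langle V_t-V_s,\mu_t+\mu_s\rangle$. Hence
$$\frac d{dt}\langle V_t,\mu_t\rangle=2\langle\partial_tV_t,\mu_t\rangle\le-6\lambda I^\eta(\mu_t)+2C_Ar_0^\gamma.$$
As $0\le\langle V_t,\mu_t\rangle\le1$, the integral $\int_0^TI^\eta(\mu_t)dt$ is bounded independently of $\eta$. Monotone convergence gives (5.4). ∎

## 6. Tanaka Coupling of Weak Solutions

We do not assume that a weak solution is the law of a stochastic process. Instead, we apply the coupling infinitesimally, through Kantorovich duality.

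Let $(\mu_t),(\tilde\mu_t)$ be as in Theorem 1. Let $c_t(v,\tilde v)\ge0$ be a cost which is bounded in $C_b^3$ uniformly in $t\le T$. Assume that $\partial_tc_t$ is bounded, jointly continuous and uniformly Lipschitz in $(v,\tilde v)$.

Let $\varrho$ be a smooth probability density supported in the ball of radius $\varepsilon$. We write $\mathcal T(t)$ for the optimal cost, with respect to $c_t$, between $\mu_t*\varrho$ and $\tilde\mu_t*\varrho$.

**Proposition 6.1 (Differentiation of the Cost).** *The function $\mathcal T$ is Lipschitz. There is a constant $C'$, independent of $\varepsilon$, such that for every $t$ some coupling $\pi$ of $\mu_t,\tilde\mu_t$ satisfies*
$$\langle c_t,\pi\rangle\le\mathcal T(t)+C'\varepsilon. \tag{6.1}$$
*For almost every $t$, it can be chosen so that also*
$$\mathcal T'(t)\le\iint(\partial_t+\mathcal K_{z,\tilde z})c_t(v,\tilde v)\,\pi(dv,d\tilde v)\,\pi(dv_*,d\tilde v_*)+C'\varepsilon\big(1+I(\mu_t)+I(\tilde\mu_t)\big), \tag{6.2}$$
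*where $z=v-v_*$ and $\tilde z=\tilde v-\tilde v_*$.*

*Proof.* For each $s$, let $\pi_s$ be an optimal plan for $\mathcal T(s)$. Fix $t$. By Kantorovich duality [25, Theorem 5.10], there are continuous functions $\phi,\tilde\phi$ such that $\phi(x)+\tilde\phi(\tilde x)\le c_t(x,\tilde x)$, with equality almost surely under every optimal plan at time $t$. They can be taken bounded by $2\|c_t\|_\infty$.

Put $\phi_\varepsilon(v)=\int\phi(v+\xi)\varrho(\xi)d\xi$, and define $\tilde\phi_\varepsilon$ likewise. Integrating the inequality against $\pi_s$ gives
$$\mathcal T(t)-\mathcal T(s)\le\langle\phi_\varepsilon,\mu_t-\mu_s\rangle+\langle\tilde\phi_\varepsilon,\tilde\mu_t-\tilde\mu_s\rangle+\langle c_t-c_s,\pi_s\rangle. \tag{6.3}$$
The functions $\phi_\varepsilon,\tilde\phi_\varepsilon$ are bounded in $C_b^2$ uniformly in $t$. By (E) and (3.5), and since $s,t$ are arbitrary, $\mathcal T$ is Lipschitz.

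Given any optimal plan $\pi^*$ at time $t$, the gluing lemma provides random variables $(v,x,\tilde v,\tilde x)$ such that
$$(v,x-v)\sim\mu_t\otimes\varrho,\qquad(\tilde v,\tilde x-\tilde v)\sim\tilde\mu_t\otimes\varrho,\qquad(x,\tilde x)\sim\pi^*.$$
The law $\pi$ of $(v,\tilde v)$ then satisfies (6.1).

Now let $t>0$ be a point at which $\mathcal T$ is differentiable and $I(\mu_t),I(\tilde\mu_t)$ are finite. By (5.4), almost every $t$ has these properties. Along some sequence $s\uparrow t$, the plans $\pi_s$ converge weakly to a plan $\pi^*$, which is optimal at time $t$ because $\mathcal T$ is continuous. We use this $\pi^*$ in the gluing, and let $(v_*,\tilde v_*)$ be an independent variable of law $\pi$. Almost surely, $z$ and $\tilde z$ are nonzero.

Divide (6.3) by $t-s$ and pass to the limit, using the continuity of the solutions in $\mathcal W_\alpha$. By (3.7), the two halves of $\mathcal S$ are separately integrable, so
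$$\mathcal T'(t)\le\mathbb E\big[\mathcal K_z\phi_\varepsilon(v)+\mathcal K_{\tilde z}\tilde\phi_\varepsilon(\tilde v)+\partial_tc_t(x,\tilde x)\big]. \tag{6.4}$$

Write $\mathcal K^n_z$ for the action of (3.6) on functions of one variable. Since $x-v$ has law $\varrho$ and is independent of $(v,v_*)$, we have $\mathbb E[\mathcal K^n_z\phi_\varepsilon(v)]=\mathbb E[\mathcal K^n_z\phi(x)]$. The same holds for the second solution.

The inequality $\phi+\tilde\phi\le c_t$ holds everywhere, and it is almost surely an equality at $(x,\tilde x)$. Therefore
$$\mathbb E\big[\mathcal K^n_z\phi_\varepsilon(v)+\mathcal K^n_{\tilde z}\tilde\phi_\varepsilon(\tilde v)\big]\le\mathbb E\big[\mathcal K^n_{z,\tilde z}c_t(x,\tilde x)\big].$$
By (3.7), we may let $n\to\infty$ on both sides and substitute the result into (6.4).

It remains to replace $(x,\tilde x)$ by $(v,\tilde v)$. The difference between $c_t$ and its translate has $C^2$ norm at most $C'\varepsilon$. By (3.7), the bound on $m$ and the Lipschitz bound on $\partial_tc_t$, the replacement costs at most the last term of (6.2). ∎

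## 7. Proof of Theorem 1

Let $\lambda,r_0,C_A$ be given by Proposition 5.2; they serve for both solutions. We mark the objects attached to $\tilde\mu_t$ with a tilde. For parameters with $r\le r_0$ and $\Lambda r^\alpha\le\epsilon_1$, to be fixed below, we set
$$c_t=w_tX,\qquad w_t(v,\tilde v)=1+\Lambda V_t(v)+\Lambda\tilde V_t(\tilde v),\qquad X(v,\tilde v)=\chi(v-\tilde v).$$
Then $1\le w_t\le3$, and $c_t$ satisfies the hypotheses of Section 6.

**1. The Pointwise Inequality.** The product rule reads
$$\mathcal K_{z,\tilde z}c_t=w_t\mathcal K_{z,\tilde z}X+X\mathcal K_{z,\tilde z}w_t+\Gamma_{z,\tilde z}(w_t,X).$$
We also have $\frac12\Gamma_{z,\tilde z}w_t\le\Lambda^2(\Gamma_zV_t+\Gamma_{\tilde z}\tilde V_t)$. Lemma 3.2 therefore gives
$$(\partial_t+\mathcal K_{z,\tilde z})c_t\le4C_0\Sigma+\Lambda X\Big\{(\partial_t+\mathcal K_z+\Lambda\Gamma_z)V_t(v)+(\partial_t+\mathcal K_{\tilde z}+\Lambda\Gamma_{\tilde z})\tilde V_t(\tilde v)\Big\}. \tag{7.1}$$
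We integrate this against $\pi\otimes\pi$, where $\pi$ is given by Proposition 6.1. All terms are integrable for almost every $t$, by (5.4) and the boundedness of $\chi$.

**2. The Positive Term.** By (2.2), $\chi(z-\tilde z)\le C(X(v,\tilde v)+X(v_*,\tilde v_*))$. Exchanging the starred and unstarred variables, we find
$$4C_0\iint\Sigma\,d\pi\,d\pi\le C_2\big\langle X(1+J_t+\tilde J_t),\pi\big\rangle+C_2\tau_M(t), \tag{7.2}$$
where
$$\tau_M(t)=\big\langle|v-v_*|^q1_{|v-v_*|>M/2},\ \mu_t\otimes\mu_t+\tilde\mu_t\otimes\tilde\mu_t\big\rangle.$$
The constant $C_2$ depends only on the kernel. In particular, it does not depend on $\Lambda$ or $r$.

**3. The Cancellation.** By (5.2) and (5.3), integrating the first expression in braces over $v_*$ gives at most
$$-2\lambda J_t(v)+3\lambda\big(J_t(v)-J^\eta_t(v)\big)+2C_Ar^\gamma.$$
The same holds for the second expression.

We now choose $\Lambda=C_2/(2\lambda)$, and then $r\le r_0$ with $\Lambda r^\alpha\le\epsilon_1$. Both depend only on $A$, $T$ and the kernel. The terms $-2\lambda\Lambda X(J_t+\tilde J_t)$ cancel the singular terms of (7.2) exactly. Since $X\le c_t$ and $X\le3M^q$, Proposition 6.1 yields, for almost every $t$,
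$$\mathcal T'(t)\le L\,\mathcal T(t)+C_2\tau_M(t)+CM^q\Delta_\eta(t)+C''\varepsilon\big(1+I(\mu_t)+I(\tilde\mu_t)\big). \tag{7.3}$$
Here
$$L=C_2+4\Lambda C_Ar^\gamma,\qquad\Delta_\eta(t)=(I-I^\eta)(\mu_t)+(I-I^\eta)(\tilde\mu_t).$$
The constant $L$ is independent of $\varepsilon,\eta,M$, and $C''$ is independent of $\varepsilon$.

**4. Removal of the Approximations.** Shifting both variables of a coupling by the same vector of law $\varrho$ shows that $\mathcal T(0)\le3\,\mathcal C_M(\mu_0,\tilde\mu_0)$. By (6.1), $\mathcal C_M(\mu_t,\tilde\mu_t)\le\mathcal T(t)+C'\varepsilon$.

We apply Grönwall's lemma to (7.3), let $\varepsilon\to0$, and then let $\eta\to0$. By (5.4), the last two terms of (7.3) disappear in these limits, leaving
$$\mathcal C_M(\mu_t,\tilde\mu_t)\le e^{LT}\Big(3\,\mathcal C_M(\mu_0,\tilde\mu_0)+C_2\int_0^T\tau_M(s)\,ds\Big).$$
By Proposition 4.2, the $q$-th moments are bounded on $[0,T]$, so $\int_0^T\tau_M\to0$ as $M\to\infty$. The theorem now follows from (2.3). ∎

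## 8. Proof of Theorems 2 and 3

As in [17], we obtain solutions of the limiting equation from the particle system.

**1. Uniqueness.** If $\mu_0$ is a Dirac mass, uniqueness is contained in Proposition 4.2i). Otherwise $0<m(\mu_0)<\infty$, and Theorem 1 with $q=\alpha$ applies. Items i) and ii) of Theorem 2 are Proposition 4.2ii) and (5.4).

**2. Existence of Kac's Process.** We use the following form of [6, Theorem 4.5.4]. Let $E$ be a compact metric space. Consider a densely defined linear operator on $C(E)$ which annihilates constants and satisfies the positive maximum principle. Then its martingale problem has a càdlàg solution from every initial point.

Take for $E$ the set of empirical measures on $N$ points with given momentum and energy. Restrictions of symmetric $C^2$ functions are dense in $C(E)$.

For symmetric $F$, we have $|\nabla F_{ij}(0)|\le C_F|v_i-v_j|$ on $E$. Each term of (1.6) is therefore $O(|v_i-v_j|^{2+\gamma})$, and $\mathcal G^NF$ is continuous.

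Each term only involves the values of $F$ on the sphere obtained by rotating $v_i-v_j$ with $v_i+v_j$ fixed. It is either a jump operator on this sphere or a nonnegative multiple of its Laplace–Beltrami operator. The positive maximum principle follows, and so a Kac process exists.

**3. Compactness.** Suppose that $\mathcal W_\alpha(\mu^N_0,\mu_0)\to0$. For $\phi\in C^2$, the process
$$\mathcal M^{N,\phi}_t=\langle\phi,\mu^N_t\rangle-\langle\phi,\mu^N_0\rangle-\int_0^t\langle\mathcal S\phi,\mu^N_s\otimes\mu^N_s\rangle\,ds$$
is a martingale. By Lemma 4.1, the process $e^{-Ct}\langle R^\alpha\psi(\cdot/R),\mu^N_t\rangle$ is a nonnegative supermartingale for each $R\ge1$. By (4.1), its initial value tends to $0$ as $R\to\infty$, uniformly in $N$.

Fix $\epsilon\in(0,1)$. Applying the maximal inequality along a rapidly increasing sequence of values of $R$, we find a compact set $\mathfrak K\subset\mathcal P_\alpha$ which contains $\{\mu^N_t:t\le T\}$ with probability at least $1-\epsilon/2$, for every $N$.

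The supermartingale property also bounds $\mathbb E\,m(\mu_t^N)$ uniformly in $N$ and $t\le T$. For $\phi\in C_c^2$, the martingale problem for $\langle\phi,\cdot\rangle^2$, the last bound in (3.5) and Doob's inequality give
$$\mathbb E\sup_{t\le T}|\mathcal M^{N,\phi}_t|^2\le\frac{C\|\phi\|_{C^1}^2}N\int_0^T\mathbb E\,m(\mu^N_s)\,ds\to0.$$

Let $(\phi_k)$ be dense in $C_c^2$ for the $C^2$ norm. We can choose $k_N\to\infty$ and $\delta_N\to0$ so that the event
$$\Omega_N=\Big\{\mu^N_t\in\mathfrak K\ \text{ and }\ |\mathcal M^{N,\phi_k}_t|\le\delta_N\ \text{ for all }t\le T,\ k\le k_N\Big\}$$
has probability at least $1-\epsilon$ for large $N$.

**4. Identification of the Limit.** Choose one path from each $\Omega_N$, along any subsequence. For every $k$ and large $N$, the map $t\mapsto\langle\phi_k,\mu^N_t\rangle$ is within $\delta_N$ of a Lipschitz function whose constant does not depend on $N$. The functionals $\langle\phi_k,\cdot\rangle$ generate the topology of $\mathfrak K$. By the Arzelà–Ascoli argument, a further subsequence converges uniformly in $\mathcal W_\alpha$ to a continuous path.

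By Lemma 3.1, the map $\mu\mapsto\langle\mathcal S\phi,\mu\otimes\mu\rangle$ is continuous on $\mathcal P_\alpha$. The limit therefore satisfies (E) for every $\phi_k$, and by (3.5) for every $\phi\in C_c^2$.

Every $\mu_0\in\mathcal P_\alpha$ is a limit of empirical measures, by the law of large numbers. We have thus constructed a weak solution on each $[0,T]$, and by uniqueness these define a global solution $(\mu_t)$.

Uniqueness also identifies every limit obtained above with $(\mu_t)$. Hence $\sup_{t\le T}\mathcal W_\alpha(\mu^N_t,\mu_t)\to0$ uniformly over the paths in $\Omega_N$. As $\epsilon$ was arbitrary, this proves Theorem 3.

**5. Optimality.** Let $\mu\notin\mathcal P_\alpha$, and let $x$ be a point of its support. Take $\phi=U(\cdot-x)$, with $r=1$ and $\eta=\epsilon_0/2$.

Suppose that $|v-x|\le\epsilon_0/2$ and that $|v_*|$ is large. Lemma 5.1i) gives $\mathcal K_z\phi(v)\le-c|z|^\alpha$, while Lemma 5.1iv) gives $\mathcal K_{-z}\phi(v_*)=0$. Thus $|\mathcal S\phi|\ge c|v_*|^\alpha$ on this set, and $\mathcal S\phi\notin L^1(\mu\otimes\mu)$. This completes the proof of Theorem 2. ∎

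## 9. Main Calculations

### 9.1 Proof of Lemma 3.2

By symmetry we may assume $Z:=|z|\ge|\tilde z|$. We write $\delta=v-\tilde v$ and $D=|z-\tilde z|\le2Z$. If $\tilde z=0$, we put $\tilde a=0$ and $\tilde\theta=0$. We first show, for a quantity $S$ defined in each case below, that
$$|\mathcal K_{z,\tilde z}X|\le CS+C\chi(\delta)\big(|z|^\gamma+|\tilde z|^\gamma\big),\qquad|\Gamma_{z,\tilde z}(w,X)|\le\tfrac12\chi(\delta)\Gamma_{z,\tilde z}w+CS. \tag{9.1}$$

**1. Difference of the Jumps.** In the Boltzmann case, let
$$\vartheta=(1+uZ^{-\gamma})^{-1/\nu},\qquad s=D\vartheta,\qquad d=a-\tilde a.$$
By (3.1), $\theta\asymp\vartheta$. We claim that, for some $C_*\ge1$ and all $\delta\ne0$,
$$|d|\le C_*s,\qquad|\mathrm{Av}\,d|\le C\Big(\frac{s^2}{|\delta|}+|\delta|(\theta^2+\tilde\theta^2)\Big). \tag{9.2}$$

Suppose first that $D\le Z/2$. Then $|\tilde z|\ge Z/2$, and (3.1) gives $|\theta-\tilde\theta|\le C\vartheta D/Z$. We also have $\big\||z|\mathrm{Id}-|\tilde z|O\big\|\le CD$. Write
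$$a=|z|\,p(\theta),\qquad\tilde a=|\tilde z|\,Op(\tilde\theta),\qquad p(\theta)=-\sin^2(\theta/2)\frac z{|z|}+\frac{\sin\theta}2e.$$
Since $|p(\theta)|\le\theta/2$ and $|p'|=1/2$, we obtain $|d|\le CD\vartheta$. Moreover,
$$|\mathrm{Av}\,d|=\big|\sin^2(\theta/2)z-\sin^2(\tilde\theta/2)\tilde z\big|\le CD\vartheta^2,$$
and $D\le D^2/|\delta|+|\delta|$. This gives (9.2).

Suppose next that $D>Z/2$. The function
$$\rho\mapsto\rho(1+u\rho^{-\gamma})^{-1/\nu}=(\rho^{-\nu}+u\rho^{-\alpha})^{-1/\nu}$$
is increasing, because $\alpha>0$. Hence both $|a|$ and $|\tilde a|$ are at most $CZ\vartheta\le Cs$. By (3.2), and according to whether or not $|z|\ge|\delta|$,
$$|\bar a|=\frac{|a|^2}{|z|}=|z|\sin^2(\theta/2)\le\frac{|a|^2}{|\delta|}+|\delta|\theta^2.$$
The same bound holds for $\tilde a$, and (9.2) follows.

**2. Increments of the Cost.** If $|\delta|\le2C_*s$, then $\chi(\delta)$ and $\chi(\delta+d)$ are both at most $C\bar\chi(s)$. Otherwise $|d|\le|\delta|/2$ and $s\le|\delta|$, so that $\chi(\delta)s^2/|\delta|^2\le C\bar\chi(s)$. We then use Taylor's formula with (2.1) and (9.2). In either case,
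$$\big|\mathrm{Av}[\chi(\delta+d)-\chi(\delta)]\big|\le C\bar\chi(s)+C\chi(\delta)(\theta^2+\tilde\theta^2),$$
$$|\chi(\delta+d)-\chi(\delta)|\le C\sqrt{\chi(\delta)\bar\chi(s)}+C\bar\chi(s).$$

Define $S=\int_0^\infty\bar\chi(s)\,du$. Since $\int_0^\infty\theta^2du=C|z|^\gamma$, and likewise for $\tilde\theta$, the first line gives the first bound in (9.1).

Any increment $\Delta w$ of $w$ has size at most $2$. The second line and Young's inequality therefore give
$$|\Delta w|\,|\chi(\delta+d)-\chi(\delta)|\le\tfrac12\chi(\delta)(\Delta w)^2+C\bar\chi(s).$$
Integrating yields the second bound in (9.1).

**3. The Landau Case.** Here we define $S=D^2Z^\gamma$. We claim that
$$|\sigma(z)-\sigma(\tilde z)|^2\le CS,\qquad|b(z)-b(\tilde z)|\le C\Big(\frac S{|\delta|}+|\delta|\big(|z|^\gamma+|\tilde z|^\gamma\big)\Big).$$
If $D\le Z/2$, both bounds follow from the mean value theorem, since $\sigma$ and $b$ are smooth away from $0$ and homogeneous of degrees $1+\gamma/2$ and $1+\gamma$. If $D>Z/2$, then each nonzero $y\in\{z,\tilde z\}$ satisfies $|y|^{2+\gamma}\le4S$ and $|y|^{1+\gamma}\le|y|^{2+\gamma}/|\delta|+|\delta||y|^\gamma$. This proves the claim.

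Now use (2.1) and $\chi(\delta)\le C|\delta|^2$; when $\delta=0$, the gradient terms vanish. We obtain the first bound in (9.1), together with $\Gamma_{z,\tilde z}X\le C\chi(\delta)S$. The second bound follows from the Cauchy–Schwarz and Young inequalities.

**4. The Bound on $S$.** In the Boltzmann case, changing variables from $u$ to $\vartheta$ gives
$$S=\nu Z^\gamma\int_0^1\bar\chi(D\vartheta)\,\vartheta^{-1-\nu}d\vartheta.$$
In both cases, therefore, $S\le CZ^\gamma D^2$. For $D\le1$, the right side equals $CZ^\gamma\chi(z-\tilde z)$.

For $D>1$, we claim that $S\le CD^q$. Since $Z\ge D/2$, this follows from the previous bound if $q=2$, and also in the Landau case. In the Boltzmann case with $q=\alpha$, we use $\alpha<\nu<2$ to find
$$S\le\nu Z^\gamma D^\nu\int_0^\infty\min(x^2,x^\alpha)\,x^{-1-\nu}dx\le CD^\alpha.$$
Finally, $D^q=\bar\chi(D)$ for $1<D\le M$. Hence $S\le C\Sigma$ in all cases, and (9.1) proves the lemma. ∎

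### 9.2 Proof of Lemma 5.1

Write $Y=[y]$. The map $y\mapsto[y]$ is $1$-Lipschitz, and
$$|\nabla U(y)|\le CY^{\alpha-1}1_{Y\le r},\qquad|\nabla^2U(y)|\le CY^{\alpha-2}1_{Y\le r},\qquad0\le r^\alpha-U(y)\le CY^\alpha. \tag{9.3}$$

**1. The Negative Term.** Suppose that $Y\le\epsilon_0\min(r,|z|)$, where $\epsilon_0\le1/32$. On the set $\{[\,\cdot\,]\le r/2\}$ we have $U=r^\alpha-[\,\cdot\,]^\alpha$. The function $[\,\cdot\,]^\alpha$ is subharmonic on every plane, since
$$\Pi_z:\nabla^2[y]^\alpha=\alpha Y^{\alpha-4}\big(2Y^2+(\alpha-2)|\Pi_zy|^2\big)\ge\alpha^2Y^{\alpha-2}. \tag{9.4}$$
In the Landau case $\alpha-2=\gamma$, and (9.4) gives
$$\mathcal K_zU(y)\le|z|^\alpha Y^\gamma\big(-\tfrac12\alpha^2+2\alpha\epsilon_0\big).$$

In the Boltzmann case, consider first the jumps with $|a|\le4Y$. For these, $|\bar a|=|a|^2/|z|\le Y/2$. The point $y+a$ is uniform on a circle with centre $y+\bar a$, and $[\,\cdot\,]\le5Y\le r/2$ on the enclosed disc. By subharmonicity,
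$$\mathrm{Av}\,U(y+a)-U(y)\le U(y+\bar a)-U(y)\le CY^{\alpha-1}|a|^2/|z|.$$
By (3.4), these jumps contribute at most $C|z|^{\alpha-1}Y^{\alpha+1-\nu}\le C\epsilon_0|z|^\alpha Y^\gamma$.

If $|a|>4Y$, then $[y+a]\ge3Y$. As $\omega$ is nonincreasing,
$$U(y+a)-U(y)\le-(3^\alpha-1)Y^\alpha.$$
By (3.3), the rate of such jumps is at least $c|z|^\alpha Y^{-\nu}$. They therefore contribute at most $-c|z|^\alpha Y^\gamma$.

In both cases, item i) follows once $\epsilon_0$ is small enough. This fixes $\epsilon_0$ and $c_1$.

**2. General Bounds.** We claim that, for all $y$ and $z\ne0$,
$$|\mathcal K_zU(y)|\le C|z|^\alpha Y^\gamma+CY^{\alpha-1}1_{Y\le r}\,|z|^{\alpha-1}\min(Y,|z|)^{2-\nu},\qquad\Gamma_zU(y)\le Cr^\alpha|z|^\alpha Y^\gamma. \tag{9.5}$$
In the Landau case this is immediate from (9.3).

In the Boltzmann case, for $|a|\le Y/2$ we use Taylor's formula, (9.3) and (3.4). The second-order term contributes at most $C|z|^\alpha Y^\gamma$, and the term $\nabla U(y)\cdot\bar a$ gives the second summand in (9.5). The contribution to $\Gamma_zU$ is at most $CY^{2\alpha-\nu}|z|^\alpha1_{Y\le2r}$, which is at most $Cr^\alpha|z|^\alpha Y^\gamma$.

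For $|a|>Y/2$, we have $|U(y+a)-U(y)|\le C\min(r,|a|)^\alpha$. Since $\gamma<0$, (3.3) gives
$$\int_0^\infty|a|^\alpha1_{|a|>Y/2}\,du\le C|z|^\alpha\int_{Y/2}^\infty s^{\gamma-1}ds\le C|z|^\alpha Y^\gamma.$$
This proves (9.5).

The second summand in (9.5) is at most $C|z|^\alpha Y^\gamma$ if $|z|\ge Y/8$. If $|z|<Y/8$, it is at most $CY^{\alpha-1}|z|^{1+\gamma}1_{Y\le r}\le Cr^\alpha|z|^\gamma$.

**3. Proof of ii).** Choose $\epsilon_1$ so small that $\Lambda\Gamma_zU(y)\le c_1|z|^\alpha Y^\gamma$, which is possible by (9.5). In the region of item i), this already gives ii).

Outside that region, either $Y>\epsilon_0r$, or $\epsilon_0|z|<Y\le\epsilon_0r$ and so $|z|<r$. In both situations,
$$|z|^\alpha Y^\gamma\le r^\alpha Y^\gamma+\epsilon_0^\gamma r^\gamma|z|^\alpha. \tag{9.6}$$
Item ii) then follows from Step 2 when $C_1$ is large enough.

**4. Proof of iii).** Let $Y_*=[y-z]$. By symmetry we may assume $Y\ge Y_*$. If $|z|\ge Y/8$, we add ii), with $\Lambda=0$, at $(y,z)$ and at $(y-z,-z)$. The indicator vanishes at both points.

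If $|z|<Y/8$, then $[\,\cdot\,]$ lies between $7Y/8$ and $9Y/8$ on the ball with diameter $[y,y-z]$. The second bound in (3.5) and (9.3) give
$$|\mathcal K_zU(y)+\mathcal K_{-z}U(y-z)|\le C|z|^{2+\gamma}Y^{\alpha-2}1_{Y\le2r}\le Cr^\alpha Y^\gamma.$$
Since $|z|\le Y_*\le Y$, the inequality (9.6) holds for both $Y$ and $Y_*$. For large $C_1$, it follows that $P(y,z)\ge(C_1-c_1)r^\alpha Y^\gamma$ and $P(y-z,z)\ge0$. This proves iii).

**5. Proof of iv).** The two quantities vanish unless $|y|\le r$ or, in the Boltzmann case, $|y+a|\le r$ for some jump $a$. In the first situation, $|z|\le r+|y-z|$. In the second, (3.2) gives
$$|z|/\sqrt2\le|z+a|\le r+|y-z|.\qquad∎$$
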